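\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Fundamental Groups for Manifolds with\\ Ricci Curvature and Diameter Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which classes of groups occur as fundamental groups of closed
Riemannian manifolds with a common dimension, a common lower Ricci curvature
bound and a common diameter bound. They are the classes obtained from finitely
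many finitely presented groups $G$, each with a finitely generated nilpotent
normal subgroup $E$, by dividing $G$ by normal subgroups contained in $E$. We
also determine the classes that occur for closed manifolds of a common dimension
with positive, or nonnegative, Ricci curvature, and we work out some explicit
families.
\end{abstract}

\section{Introduction}\label{intro}

The class $\calM(n,D)$ of closed connected Riemannian $n$-manifolds with
$\Ric\ge-(n-1)$ and diameter at most $D$ is precompact, by a theorem of
M. Gromov (\cite{gromov-book}). A basic problem is to describe its fundamental
groups. Any one finitely presented group occurs for some $n$ and $D$, so the
problem is to decide which infinite families occur for a single pair $(n,D)$.
With a lower volume bound only finitely many groups occur (\cite{anderson}).
Without one, lens spaces and nilmanifolds give infinitely many.

The strongest known restrictions are due to V. Kapovitch and B. Wilking
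(Theorem 7, \cite{kw}). The fundamental group $\Gamma$ of a manifold in
$\calM(n,D)$ has a nilpotent normal subgroup $N$, with a bounded central series
of cyclic groups, such that $\Gamma/N$ belongs to a finite list. The irreducible
rational representations of $\Gamma/N$ arising from $N$ also belong to a finite
list. A partial converse of Wilking is reported in \cite{kw}: groups obeying
these restrictions can be realized after they are divided by suitable finite
normal subgroups. The torsion of $N$ is thus left open in both directions. It is
discarded in the converse, and the restrictions say nothing about how $\Gamma$
acts on it.

For closed manifolds of positive Ricci curvature the fundamental group is
finite, and torsion is the whole problem. In a fixed dimension there is a
nilpotent subgroup of bounded index (\cite{kw}). It was long asked whether this
subgroup can be taken abelian, as K. Fukaya and T. Yamaguchi conjectured for
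sectional curvature (\cite{fy}). E. Bru\`e, A. Naber and D. Semola showed that
it cannot, using nine-dimensional examples built from finite Heisenberg groups
(\cite{bns}).

In this work we give necessary and sufficient conditions in both settings. Our
arguments have a parallel in T. Payne's treatment of the Ricci flow for nilmanifolds
(\cite{payne}). There a metric is recorded by the squared lengths $q_i$ of fixed
basis vectors, the evolution is followed through the functions $\ln q_i$, and
the Lie bracket enters the curvature only through the monomials $q_l/(q_jq_k)$.
When the lengths separate into different orders of magnitude, some monomials
tend to zero and the curvature no longer sees the corresponding brackets. Separated
scales appear here in two ways. To construct manifolds, we add the layers of a
nilpotent group at widely separated scales. To find restrictions, we control the
logarithms of the lengths of deck transformations, and recover the layers from
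their orders of magnitude.

The paper is arranged as follows. Section \ref{preliminaries} gives a
calculation with structure constants for torus bundles and collects the known
theorems that we use. In Section \ref{extensions} we show that a submanifold of
codimension at least three can be drilled out of a manifold, at the cost of two
dimensions, without losing a Ricci or diameter bound (Theorem \ref{drill}). This
removes the obstruction to realizing a group extension by a torus bundle.
Section \ref{lengths} contains the estimates for lengths of deck
transformations.

The main results are in Section \ref{classification}. Theorem \ref{main} says
that a class of groups is realized in some $\calM(n,D)$ if and only if there are
finitely many finitely presented groups $G$, each with a finitely generated
nilpotent normal subgroup $E$, such that every group in the class has the form
$G/K$ with $K\le E$. Theorem \ref{positive} says that for closed manifolds of
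positive Ricci curvature the restriction of Kapovitch and Wilking is the only
one. In particular, finite nilpotent groups of any given step and number of
generators all occur in one dimension. We do not try to find the least dimension
for a given class.

Section \ref{examples} treats unitriangular groups and some metacyclic groups.
The latter show that the restrictions in Theorem 7 of \cite{kw} are not
sufficient.

\section{Preliminaries}\label{preliminaries}

\subsection{Structure constants and torus bundles}

Let a nilpotent Lie algebra have structure constants $\alpha_{jk}^l$ in a basis
$\{x_i\}$. For the inner product $\sum q_i\,dx^i\otimes dx^i$, the structure
constants in the normalized basis are
\begin{equation}\label{monomial}
\sqrt{\frac{q_l}{q_jq_k}}\;\alpha_{jk}^l ,
\end{equation}
and the Ricci form is quadratic in them (Section 2, \cite{payne}). If $x_l$ is
central, then $q_l$ occurs only in numerators. Letting $q_l\to0$ therefore
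erases the $x_l$-components of the bracket and changes nothing else. The same
rescaling underlies the almost flat metrics of \cite{gromov-flat}. We need a
version in which the structure constants are functions.

A {\em model} consists of a closed connected Riemannian manifold $(Y,g)$ and
flat real vector bundles $V_1,\ldots,V_m$ over $Y$, where $m\ge0$, with fiber
metrics $Q_1,\ldots,Q_m$ that need not be parallel. Using the flat connections,
give the total space $Z$ of $V_1\oplus\cdots\oplus V_m$ the metric
$g+Q_1+\cdots+Q_m$. This metric is locally invariant under translations of the
fibers, so its curvature is bounded. For $\kappa\le0$, we speak of a
{\em $(\kappa,D)$-model} if $\Ric_Z>\kappa$ and $\diam Y<D$.

A {\em lattice} for a group $\pi$ is a $\pi$-module $L$ that is free abelian of
finite rank. When $\pi=\pi_1(Y)$, it defines a flat bundle of tori
$(L\otimes\R)/L$ over $Y$. A {\em torus bundle of type $L$} is a torsor for this
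bundle of groups. Such bundles are classified by their Euler classes in the
twisted cohomology group $H^2(Y;L)$.

\begin{lemma}\label{torus}
Let $(Y;V_1,\ldots,V_m)$ be a $(\kappa,D)$-model in which $V_1$ is the flat
bundle defined by $L\otimes\R$, and let $P\to Y$ be any torus bundle of type
$L$. Then $P$ has a metric that makes it, with the pullbacks of
$V_2,\ldots,V_m$, a $(\kappa,D)$-model.
\end{lemma}

\begin{proof}
Choose a translation-invariant connection on $P$, lift $g$ horizontally, and
give the tori the metrics $qQ_1$ for a constant $q>0$. Locally, let $\{X_j\}$ be
an orthonormal frame of $Y$ and let $\{E_l\}$ be a union of orthonormal frames
of the $V_i$. Together they form an orthonormal frame of $Z$. The new total
space has the orthonormal frame obtained by replacing $X_j$ with its horizontal
lift, and $E_l$ with $q^{-1/2}E_l$ whenever $E_l$ lies in $V_1$. The two frames
have the same structure functions, with one exception. As in \eqref{monomial},
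the bracket of the lifts of $X_j$ and $X_k$ acquires vertical components
$\pm\sqrt q\,\Omega_{jk}^l$, where $\Omega$ is the curvature of the connection.
The Ricci tensor is a universal polynomial in the structure functions and their
derivatives along the frame. Hence it converges uniformly to that of $Z$ as
$q\to0$. The diameters of the tori tend to zero as well.
\end{proof}

Torus bundles alone do not produce all the groups we want.

\begin{example}\label{heis}
The Heisenberg group modulo a prime $p$ is a central extension of $(\Z/p)^2$ by
$\Z/p$. Suppose that its class lifted to $H^2((\Z/p)^2;\Z)$. It would then be a
quotient of a central extension of $(\Z/p)^2$ by $\Z$. But such an extension is
abelian, since its commutator is a bilinear map from a finite group to $\Z$. The
obstruction to lifting is a cohomology class of degree three.
\end{example}

\subsection{Nilpotent pairs and presentations}

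A group has {\em length at most $h$} if it has a central series with $h$ cyclic
factors. This is the same as having a nilpotent basis of length at most $h$ in
the sense of \cite{kw}, and it passes to subgroups and quotients.

A {\em nilpotent pair} $(G,E)$ is a finitely presented group $G$ together with a
finitely generated nilpotent normal subgroup $E$. A {\em quotient of the pair}
is a group isomorphic to $G/K$, where $K$ is normal in $G$ and contained in $E$.
There are only countably many nilpotent pairs up to isomorphism.

Let $M$ be in $\calM(n,D)$, let $\Gamma=\pi_1(M)$, and let $x$ be a point of the
universal cover $\widetilde M$. For $R>2D$, the set
$\{\gamma : d(x,\gamma x)<R\}$ generates $\Gamma$, and the relations
$\gamma_1\gamma_2=\gamma_3$ holding in this set are defining relations
(\cite{macbeath}, \cite{gromov-book}). We use this as follows.

\begin{lemma}\label{table}
Let $N$ be a normal subgroup of $\Gamma$ that is normally generated by elements
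moving $x$ by less than $R$, where $R>2D$. Let $q$ be the image of $x$ in
$\widetilde M/N$. Then $\Gamma/N$ is presented by the set
$S=\{f\in\Gamma/N : d(q,fq)<R\}$ and its partial multiplication table. If at
most $C$ elements of $\Gamma/N$ move $q$ by less than $\eta>0$, then $|S|$ is
bounded in terms of $n,R,C$ and $\eta$.
\end{lemma}

\begin{proof}
The presentation of $\Gamma$ gives a homomorphism from $\Gamma$ to the group
presented by $S$ and its table. It kills the normal generators of $N$, and so
induces an inverse to the natural map from that group to $\Gamma/N$. The bound
on $|S|$ follows by packing balls of radius $\eta/2$ and using the
Bishop--Gromov inequality.
\end{proof}

\subsection{Manifolds with a lower Ricci bound}

\begin{theorem}[Theorem 6 and Corollary 2, \cite{kw}]\label{KW}
Given $n$ and $D$, there are $\eps_0>0$ and $C_0\ge1$ with the following
property. For each $M$ in $\calM(n,D)$ there are $\eps\ge\eps_0$ and a normal
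subgroup $N$ of $\pi_1(M)$ of length at most $n$ such that, for every $p\in M$,
the image of $\pi_1(B_\eps(p),p)$ in $\pi_1(M,p)$ contains $N$ with index at
most $C_0$. If $\Ric\ge0$, then $\pi_1(M)$ has a subgroup of length at most $n$
whose index is bounded in terms of $n$.
\end{theorem}

The image of $\pi_1(B_\eps(p),p)$ is generated by loops of length at most $3D$,
and a subgroup of index at most $C_0$ is generated by words of length at most
$2C_0$. Thus, for every $x\in\widetilde M$, the group $N$ is generated by
elements that move $x$ by at most $6C_0D$. Moreover, each point of
$\widetilde M/N$ is moved less than $\eps_0$ by at most $C_0$ elements of
$\pi_1(M)/N$.

\begin{theorem}[Theorem 1.1, \cite{cn}]\label{CN}
Let $\sigma:[0,1]\to X$ be a minimizing geodesic of length $\ell$ in a complete
$n$-manifold with $\Ric\ge-(n-1)$, and let $\delta>0$. There are positive
constants $C,\alpha,r_0$, depending only on $n,\ell,\delta$, such that
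\[ d_{GH}\big(B_r(\sigma(s)),B_r(\sigma(t))\big)\le C\,r\,|s-t|^\alpha \]
for all $r<r_0$ and all $s,t\in[\delta,1-\delta]$.
\end{theorem}

For functions $b^1,\ldots,b^k$, put
$e(b)=\sum_{j,l}|\langle\nabla b^j,\nabla b^l\rangle-\delta_{jl}|
+\sum_j|\nabla^2b^j|^2$. The first three parts of the next theorem are due to
J. Cheeger and T. Colding (\cite{cc96}, \cite{cc-structure}). The last is
Lemma 2.1 of \cite{kw}.

\begin{theorem}\label{CC}
Let $(X_i,x_i)$ be complete pointed $n$-manifolds with
$\Ric\ge-(n-1)\delta_i$, where $\delta_i\le1$, that converge to $(X,x)$ in the
pointed Gromov--Hausdorff topology.
\begin{enumerate}
\item\label{regular} The normalized volumes subconverge to a locally doubling
measure $\nu$. At $\nu$-almost every point, the tangent cone is unique and equal
to some $\R^k$ with $k\le n$.
\item\label{split} If $\delta_i\to0$, every line in $X$ splits off
isometrically.
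\item\label{harmonic} If $\delta_i\to0$ and $X=\R^k$, there are uniformly
Lipschitz harmonic functions $b_i^1,\ldots,b_i^k$ on $B_2(x_i)$ such that the
average of $e(b_i)$ over $B_2(x_i)$ tends to zero.
\item\label{product} Suppose that $\delta_i\to0$ and $R_i\to\infty$, and that
$b_i^1,\ldots,b_i^k$ are uniformly Lipschitz harmonic functions on
$B_{R_i}(x_i)$. If the average of $e(b_i)$ over $B_R(x_i)$ tends to zero for
every $R$, then $X=\R^k\times Y$ for some space $Y$.
\end{enumerate}
\end{theorem}

\section{Realizing group extensions}\label{extensions}

In this section we remove the obstruction met in Example \ref{heis}.

\subsection{Drilling}

Let $\Sigma$ be a closed submanifold of codimension $k\ge3$ in a closed
connected manifold $Y$, and let $T$ be an open tubular neighborhood of $\Sigma$.
We say that
\[ Y'=\big((Y\setminus T)\times S^2\big)\cup\big(\partial T\times D^3\big) \]
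is obtained by {\em drilling} $\Sigma$. When $\Sigma$ is empty, $Y'=Y\times S^2$.
The projection $Y'\to Y\setminus T$ has a section, and by van Kampen's theorem
and general position, $Y'\to Y$ induces an isomorphism of fundamental groups.

The warping functions below are of the kind introduced by J.-P. Sha and D. Yang
for surgery on round product neighborhoods (\cite{sha-yang}). A conformal change
lets us dispense with any assumption on the geometry of $\Sigma$. Conformal
changes near a singular set are used for a related purpose in \cite{sw}.

\begin{theorem}\label{drill}
Let $(Y;V_1,\ldots,V_m)$ be a $(\kappa,D)$-model and let $Y'$ be obtained from
$Y$ by drilling. Then $Y'$ and the pullbacks of the flat bundles $V_l$ have
metrics that make them a $(\kappa,D)$-model.
\end{theorem}

\begin{proof}
If $\Sigma$ is empty, take the product with a small round sphere. Otherwise let
$\rho$ be the distance from $\Sigma$, pulled back to the total space $Z$. For
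small $\rho$ the metric of $Z$ is $d\rho^2+g_\rho$. Let $S$ be the shape
operator of the level sets, let $H=\tr S$, and put $\beta=(k-2)/2$. The standard
expansion for tubes and the Gauss equation give
\begin{equation}\label{tube}
S=\frac{\Pi}{\rho}+O(1),\qquad H=\frac{2\beta+1}{\rho}+O(1),\qquad
\Ric(g_\rho)=\frac{2\beta}{\rho^2}\,\Pi+O(\rho^{-1}),
\end{equation}
where $\Pi$ is an orthogonal projection of rank $k-1$. For small $\eps>0$, set
\[ u=(\eps/\rho)^\beta,\qquad w=1-u,\qquad \phi=\frac{2\eps}{\beta}\sqrt w , \]
and on $\{\rho>\eps\}\times S^2$ define
\begin{equation}\label{metrics}
\tilde g=w^{-1}d\rho^2+g_\rho+\phi^2g_{S^2},\qquad
\hat g=e^{2\delta u}\,\tilde g,\qquad \delta=\frac{1}{2\mu(\beta+1)},
\end{equation}
where $\mu=\dim Z+2$. A prime will denote $d/d\rho$, so that $w'=\beta u/\rho$
and $w''=-\beta(\beta+1)u/\rho^2$. All constants below are independent of
$\eps$.

Let $s$ be radial arc length for $\tilde g$, measured from $\rho=\eps$. Then
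$\rho_{ss}=w'/2$ and $\rho_s(0)=0$, so $\rho$ is a smooth even function of $s$.
The function $\phi=(2\eps/\beta)\rho_s$ is odd, with $\phi_s(0)=1$. Hence both
metrics extend smoothly when the two-spheres are collapsed at $\rho=\eps$.

We compute the Ricci tensor of $\tilde g$ in an orthonormal frame. The level
sets of $s$ have shape operator $\sqrt w\,S\oplus\frac{w'}{2\sqrt w}I_2$. By the
Riccati, Gauss and Codazzi equations, for $X$ tangent to a level set of $\rho$
in $Z$,
\begin{align*}
\widetilde{\Ric}(\partial_s,\partial_s)
 &=w\Ric_Z(\partial_\rho,\partial_\rho)-\tfrac12w'H-w'',\\
\widetilde{\Ric}(\partial_s,X)&=\sqrt w\,\Ric_Z(\partial_\rho,X),\\
\widetilde{\Ric}(X,X)
 &=w\Ric_Z(X,X)+u\Ric(g_\rho)(X,X)-\tfrac32w'\langle SX,X\rangle .
\end{align*}
The tangent planes of the two-spheres consist of eigenvectors with eigenvalue
\[ \lambda=\frac1{\phi^2}-\frac{(w')^2}{4w}-\tfrac12w''-\tfrac12w'H . \]
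With $z=\eps/\rho$, Cauchy's mean value theorem gives
\[ \frac1{\phi^2}-\frac{(w')^2}{4w}
 =\frac{\beta^2}{4\eps^2}\cdot\frac{1-z^{2\beta+2}}{1-z^\beta}
 \ge\frac{\beta^2}{4\eps^2}\cdot\frac{2\beta+2}{\beta}\,z^{\beta+2}
 =-\tfrac12w''. \]
Therefore $\lambda\ge-\frac12w'H-w''$. By \eqref{tube},
\begin{align*}
-\tfrac12w'H-w''&=\frac{u}{\rho^2}\Big(\frac\beta2+O(\rho)\Big),\\
u\Ric(g_\rho)-\tfrac32w'S&=\frac{u}{\rho^2}\Big(\frac\beta2\,\Pi+O(\rho)\Big).
\end{align*}
Now $w$ and $\sqrt w$ are both $1+O(u)$, the tensor $\Ric_Z$ is bounded, and
$\kappa\le0$. It follows that
\begin{equation}\label{first}
\widetilde{\Ric}\ge\kappa\tilde g
 +\frac{u}{\rho^2}\Big(\frac\beta2\,ds^2-C\rho\,\tilde g\Big).
\end{equation}

The conformal factor absorbs the error term. With respect to $\tilde g$, the
Hessian of $w$ has the three blocks $ww''+\frac12(w')^2$, $\;ww'S$ and
$\frac12(w')^2I_2$. In particular $\Delta w=w(w''+Hw')+\frac32(w')^2$, and
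\begin{gather*}
\nabla^2w\ge-\frac{u}{\rho^2}\big(\beta(\beta+1)\,ds^2+C\rho\,\tilde g\big),\\
\Delta w\ge\frac{u}{\rho^2}(\beta^2-C\rho),\qquad
|\nabla w|^2\le\frac{\beta^2u}{\rho^2}.
\end{gather*}
We insert these bounds and \eqref{first} in the formula
\[ \widehat{\Ric}=\widetilde{\Ric}+(\mu-2)\big(\delta\nabla^2w+\delta^2dw^2\big)
 +\big(\delta\Delta w-(\mu-2)\delta^2|\nabla w|^2\big)\tilde g . \]
Because $(\mu-2)\delta(\beta+1)\le\frac12$, the result is
\[ \widehat{\Ric}\ge\Big(\kappa+\frac{u}{\rho^2}
 \big(\tfrac12\delta\beta^2-C\rho\big)\Big)\tilde g . \]
So there is $\rho_0>0$, independent of $\eps$, such that
$\widehat{\Ric}>\kappa\tilde g\ge\kappa\hat g$ for $\eps\le\rho\le\rho_0$.

Multiply $u$ by a fixed cutoff function of $\rho$ that equals one for
$\rho\le\rho_0/2$ and zero for $\rho\ge\rho_0$. Then \eqref{metrics} defines
$\hat g$ globally. On $\{\rho\ge\rho_0/2\}$ we have $u\to0$ in $C^2$ as
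$\eps\to0$. There $\hat g$ is a warped product whose base metric tends to that
of $Z$ in $C^2$. The radius of its two-spheres tends to zero, as do the first
two derivatives of the logarithm of that radius. Thus $\widehat{\Ric}>\kappa$
everywhere when $\eps$ is small. The metric $\hat g$ is the metric of a model
over $Y'$, with fiber metrics $e^{2\delta u}Q_l$.

It remains to bound the diameter. Fix a small $\eta>0$ and a finite
$\eta/2$-net in $\{\rho\ge\eta\}\subset Y$. Join each pair of its points by a
path that misses $\Sigma$ and has length less than $\diam Y+\eta$. For small
$\eps$, these paths lift along a section to paths in $Y'$ obeying the same
bound, and every point of $Y'$ is within $C\eta$ of the lifted net, with $C$
independent of $\eta$. Hence $\diam Y'<D$ if first $\eta$ and then $\eps$ are
small.
\end{proof}

\subsection{Abelian extensions}

\begin{prop}\label{extension}
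Let $Y$ be a closed connected manifold of dimension $d\ge3$ with fundamental
group $\pi$. Let $1\to A\to\Gamma\to\pi\to1$ be an extension with abelian
kernel, and suppose that the $\pi$-module $A$ is a quotient of a lattice $L$.
Then there are a manifold $Y'$, obtained from $Y$ by $d-1$ drillings, and a
torus bundle $P\to Y'$ of type $L$, such that $\pi_1(P)\to\pi_1(Y')$ is
isomorphic to $\Gamma\to\pi$. The inclusion of a fiber induces the given map
$L\to A$.
\end{prop}

\begin{proof}
Let $B$ be a CW complex of type $K(\pi,1)$. The classifying map of $Y$ may be
taken to have image in the skeleton $B^{(d)}$. Suppose that the classifying map
of a closed manifold has image in $B^{(k)}$, where $k\ge3$. After a homotopy it
is transverse to one interior point of each of the finitely many $k$-cells that
it meets. The preimage of these points is a closed submanifold of codimension
$k$. Once that submanifold is drilled, the classifying map misses the points and
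can be deformed into $B^{(k-1)}$. After $d-2$ drillings we reach a manifold
$Y''$ whose classifying map has image in $B^{(2)}$.

Let $L'$ be the kernel of $L\to A$, and let $c\in H^2(B;A)$ be the class of the
extension. Since $H^3(B^{(2)};L')=0$, the pullback of $c$ to $Y''$ lifts to a
class $e_0\in H^2(Y'';L)$.

Choose generators $v_1,\ldots,v_r$ of the abelian group $L'$. Take disjoint
balls $B_1,\ldots,B_r$ in $Y''$, and in each $B_j$ an unknotted sphere
$\Sigma_j$ of codimension three. Intersection with a disk spanning $\Sigma_j$
defines a class $\alpha_j\in H^2(B_j\setminus\Sigma_j,\partial B_j;\Z)$, which
takes the value one on a linking two-sphere. Let $Y'$ be obtained by drilling
$\bigcup\Sigma_j$. Extending by zero and pulling back, we get a class
\[ e=e_0+\sum_j\alpha_j\otimes v_j\in H^2(Y';L) \]
that is still a lift of $c$. The linking spheres lift to $Y'$, and $e_0$
vanishes on them because they are contractible in $Y''$. So the image of
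$e:\pi_2(Y')\to L$ contains $L'$.

Let $P$ be the torus bundle with Euler class $e$. Since $e$ lifts $c$, there is
a map of fibrations from $P\to Y'$ to $K(\Gamma,1)\to B$ that induces $L\to A$
on the fundamental groups of the fibers. It maps the exact sequence
\[ \pi_2(Y')\xrightarrow{\ e\ }L\to\pi_1(P)\to\pi\to1 \]
to $1\to A\to\Gamma\to\pi\to1$. Consequently the image of $e$ is exactly $L'$,
and $\pi_1(P)\to\Gamma$ is an isomorphism.
\end{proof}

\section{Lengths of deck transformations}\label{lengths}

Throughout this section, $X$ is a complete $n$-manifold with $\Ric\ge-(n-1)$,
and $\bar X\to X$ is a regular Riemannian covering with abelian deck group $A$,
written additively. For $a\in A$ and $q\in X$, define the {\em length}
\[ |a|_q=d(\bar q,a\bar q), \]
where $\bar q$ is any lift of $q$. The length is subadditive in $a$ and
$2$-Lipschitz in $q$. At each point, only finitely many elements have length
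below a given bound.

\subsection{Comparing lengths at different points}

We first show that $\ln|a|_q$ varies by a bounded amount along the interior of a
minimizing geodesic, however short $a$ may be.

\begin{lemma}\label{geodesic}
Let $\sigma:[0,1]\to X$ be a minimizing geodesic of length at most $\ell$. Then
$|a|_{\sigma(t)}\le C(n,\ell,\delta)\,|a|_{\sigma(s)}$ for all $a\in A$ and all
$s,t\in[\delta,1-\delta]$.
\end{lemma}

\begin{proof}
After enlarging the metric, we may assume that $\sigma$ has length $\ell$. It is
enough to prove the inequality with constant $4$ when $|s-t|$ is smaller than a
number depending only on $n,\ell,\delta$. If this fails, there is a sequence of
examples with $|s_i-t_i|\to0$ and
\[ |a_i|_{\sigma_i(t_i)}>4r_i,\qquad\text{where}\quad
 r_i=|a_i|_{\sigma_i(s_i)}>0. \]
The Lipschitz property forces $r_i\to0$.

Let $W_i$ be the quotient of $\bar W_i=\bar X_i\times\R$ by the cyclic group
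generated by $(x,y)\mapsto(a_ix,y+2r_i)$. Lift $\sigma_i$ to $\bar\sigma_i$. The
curve $(\bar\sigma_i,0)$ is minimizing in $\bar W_i$, and its image is
minimizing in $W_i$, because both spaces have $1$-Lipschitz projections to
$X_i$.

Every nontrivial element of the cyclic group moves $(\bar\sigma_i(t_i),0)$ by at
least $4r_i$. So the closed $r_i$-ball about this point projects isometrically
onto the corresponding ball in $W_i$. Now apply Theorem \ref{CN} in both
$\bar W_i$ and $W_i$. It shows that the closed $r_i$-balls about
$(\bar\sigma_i(s_i),0)$ and about its image, rescaled to have radius one,
subconverge to the same compact metric space. The projections between them
subconverge to a $1$-Lipschitz surjection of this space onto itself, and such a
map is an isometry. However, the points $(\bar\sigma_i(s_i),\pm r_i)$ are at
distance $2r_i$, while their images are at distance at most $r_i$. This is a
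contradiction.
\end{proof}

\begin{lemma}\label{most}
Given $n,R$ and $\eta>0$, there is $C$ such that every ball $B=B_R(p)$ in $X$
contains a set $U$ with $\vol U\ge(1-\eta)\vol B$ and
\[ |a|_q\le C|a|_{q'}\qquad\text{for all $a\in A$ and all $q,q'\in U$.} \]
\end{lemma}

\begin{proof}
For almost every $(x,y)\in B\times B$, neither point is in the cut locus of the
other. Let $\sigma:[0,1]\to X$ be the minimizing geodesic from $x$ to $y$.
Replace $y$ by $y'=\sigma(1-\delta)$, and then $x$ by
$x'=\sigma(\delta(1-\delta))$. Each step contracts one coordinate toward the
other by the factor $1-\delta$. Each step is injective and, by Bishop's
comparison theorem, has Jacobian at least $1-C(n,R)\delta$. The resulting pairs
lie in $B'\times B'$, where $B'=B_{(1+2\delta)R}(p)$, and
$\vol B'\le(1+C(n,R)\delta)\vol B$.

So, for a suitable $\delta=\delta(n,R,\eta)$, the pairs $(x',y')$ fill all but a
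fraction $\eta$ of $B\times B$. By Lemma \ref{geodesic}, lengths at $x'$ and
$y'$ are uniformly comparable. By Fubini's theorem, some $x'$ is paired with a
set $U$ of the required volume.
\end{proof}

\subsection{Euclidean scales}

Fix a distance that metrizes pointed Gromov--Hausdorff convergence. Say that $X$
is {\em $\eps$-Euclidean at $(q,r)$} if $(r^{-1}X,q)$ is at distance less than
$\eps$ from $(\R^k,0)$ for some $k$ with $0\le k\le n$. A {\em dyadic scale} is
a number $2^{-j}$ with $j\ge0$. The next two lemmas adapt the argument by which
Kapovitch and Wilking bound the number of generators of $\pi_1$ (Section 2,
\cite{kw}). We need to choose the base point inside a prescribed set.

\begin{lemma}\label{scales}
Given $n$ and $\eps,\theta>0$, there is $C$ with the following property. Every
measurable set $U\subset B_1(p)$ with $\vol U\ge\theta\vol B_1(p)$ contains a
point $q$ such that $X$ is $\eps$-Euclidean at $(q,r)$ for all but at most $C$
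dyadic scales $r$.
\end{lemma}

\begin{proof}
Call a dyadic scale $r$ {\em bad} for $q$ if the manifold is not
$\eps$-Euclidean at $(q,r)$. Consider sequences of sets
$U_i\subset B_{r_i}(y_i)\subset X_i$ with $r_i\le1$. Call such a sequence
{\em admissible} if the density of $U_i$ in $B_{r_i}(y_i)$ is bounded away from
zero, and if the number of bad scales below $r_i$ tends to infinity uniformly
over the points of $U_i$. If the lemma fails, an admissible sequence exists. We
pass to subsequences freely.

Given an admissible sequence, let $(r_i^{-1}X_i,y_i)$ converge to a space
$X_\infty$ with limit measure $\nu$. The restrictions of the normalized volumes
to the $U_i$ converge to $h\nu$, where $0\le h\le1$ and $h\ne0$. Choose a
Lebesgue point of $h$ at which $h>0$ and the tangent cone is Euclidean. Take
balls about points converging to it, let their radii decrease slowly enough
relative to $r_i$, and intersect them with the $U_i$. This yields a new
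admissible sequence whose radii tend to zero and whose rescaled limit is that
tangent cone.

We may therefore choose an admissible sequence with $r_i\to0$ and rescaled limit
$\R^k$, where $k$ is as large as possible. Let $b_i$ be the functions on
$r_i^{-1}X_i$ provided by Part \ref{harmonic} of Theorem \ref{CC}. By the weak
type inequality for the maximal function, outside a subset of $B_{r_i}(y_i)$
whose density tends to zero, the averages of $e(b_i)$ over all the balls
$B_r(q)$ with $r\le r_i$ tend to zero uniformly. By the Vitali covering lemma,
the points $q\in U_i$ such that $U_i$ has density less than $\theta'$ in some
$B_r(q)$ with $r\le r_i$ form a set of density at most $C(n)\theta'$. For a
small fixed $\theta'$, choose $q_i\in U_i$ outside both exceptional sets.

Let $\rho_i$ be the largest dyadic scale below $r_i$ such that $X_i$ is not
$\eps/2$-Euclidean at $(q_i,\rho_i)$. Since $(r_i^{-1}X_i,q_i)$ converges to
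$\R^k$, we have $\rho_i/r_i\to0$. By Part \ref{product} of Theorem \ref{CC},
$(\rho_i^{-1}X_i,q_i)$ converges to a product $\R^k\times Y$. By the choice of
$\rho_i$, the geodesic space $Y$ is not a point.

A small move of the base point changes the pointed distance by a small amount.
Hence there is $K=K(n,\eps)$ such that no point of $B_{\rho_i}(q_i)$ has a bad
scale between $K\rho_i$ and $r_i$. It follows that the sets
$U_i\cap B_{\rho_i}(q_i)$ form an admissible sequence. But the Euclidean tangent
cones of $\R^k\times Y$ have dimension greater than $k$, so the second paragraph
contradicts the maximality of $k$.
\end{proof}

Call $a\in A$ {\em indecomposable at $q$} if it is not a sum of two elements of
length at most $\frac23|a|_q$. By induction on length, every element of $A$ is a
sum of indecomposable elements that are no longer than it.

\begin{lemma}\label{midpoint}
There is $\eps=\eps(n)>0$ such that, if $r\le\eps$ and $X$ is $\eps$-Euclidean
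at $(q,r)$, then no element $a$ with $r\le|a|_q\le2r$ is indecomposable at $q$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $a_i$ with $r_i\to0$ and
$(r_i^{-1}X_i,q_i)\to(\R^k,0)$. The rescaled covers subconverge equivariantly to
a space $\bar X_\infty$ with a closed group of isometries whose orbit space is
$\R^k$ (\cite{fy}). Lines in $\R^k$ lift to lines. By Part \ref{split} of
Theorem \ref{CC}, $\bar X_\infty=\R^k\times W$, and the orbits are the sets
$\{v\}\times W$. So any two points in the orbit of the base point have a
midpoint in that orbit. For large $i$, this gives $b_i\in A_i$ such that both
$b_i$ and $a_i-b_i$ have length at most $\frac23|a_i|_{q_i}$, a contradiction.
\end{proof}

\section{The classification}\label{classification}

\subsection{Ricci curvature and diameter bounds}

\begin{theorem}\label{main}
For a class $\calC$ of groups, the following are equivalent.
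\begin{enumerate}
\item\label{geom} There are $n$ and $D$ such that every group in $\calC$ is the
fundamental group of a manifold in $\calM(n,D)$.
\item\label{alg} There are finitely many nilpotent pairs such that every group
in $\calC$ is a quotient of one of these pairs.
\end{enumerate}
\end{theorem}

The familiar collapsing families show what the pairs look like.

\begin{example}
The fundamental groups of lens spaces are quotients of the pair $(\Z,\Z)$. Let
$G$ be the free two-step nilpotent group on three generators. The quotients of
$(G,G)$ include every lattice in the three-dimensional Heisenberg group, and
also all the finite groups of Example \ref{heis}. Pairs with $E=1$ describe
finite classes, such as those arising under a lower volume bound.
\end{example}

\begin{proof}[Proof of Theorem \ref{main}]
Assume Statement \ref{alg}. We can equalize dimensions by taking products with
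spheres, so it suffices to treat one pair $(G,E)$. The group $F=G/E$ is finitely
presented. Refine the lower central series of $E$ by the torsion subgroups of
its factors. This gives a $G$-invariant central series
$E=E_0\ge\cdots\ge E_h=1$ in which each factor is a lattice for $F$ or is
finite. A finite module is a quotient of the permutation module on its elements.
So each $E_{l-1}/E_l$ is a quotient of a lattice $L_l$ for $F$.

Fix a closed Riemannian four-manifold $Y_0$ with fundamental group $F$, and
fiber metrics on the flat bundles $V_l$ defined by the $L_l\otimes\R$. This is a
$(\kappa,D_0)$-model for some $\kappa<0$ and $D_0$, which depend only on the
choices made so far.

Let $\Gamma=G/K$ be any quotient of the pair, and let $N_l$ be the image of
$E_l$ in $\Gamma$. Then $\Gamma/N_0=F$, and $N_{l-1}/N_l$ is a quotient of
$L_l$. Suppose that we have a $(\kappa,D_0)$-model over a manifold $Y_{l-1}$
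with fundamental group $\Gamma/N_{l-1}$, whose flat bundles are those defined by
$L_l,\ldots,L_h$. Apply Proposition \ref{extension} to
$\Gamma/N_l\to\Gamma/N_{l-1}$ and the lattice $L_l$, and call the resulting
torus bundle $Y_l$. By Theorem \ref{drill} and Lemma \ref{torus}, there is a
$(\kappa,D_0)$-model over $Y_l$ with the flat bundles defined by
$L_{l+1},\ldots,L_h$. Moreover,
\[ \dim Y_l=3\dim Y_{l-1}-2+\operatorname{rank}L_l . \]
The last manifold $Y_h$ has fundamental group $\Gamma$, Ricci curvature greater
than $\kappa$, and diameter less than $D_0$. Its dimension does not depend on
$K$. A fixed rescaling now gives Statement \ref{geom}.

For the converse, let $M_i$ be any sequence in $\calM(n,D)$, with fundamental
groups $\Gamma_i$. We will show that infinitely many $\Gamma_i$ are quotients of
one nilpotent pair. This is enough: if Statement \ref{alg} failed, we could
enumerate the pairs and choose $\Gamma_i\in\calC$ that is a quotient of none of
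the first $i$. We pass to subsequences freely, and all constants are independent
of $i$.

\smallskip
{\em Step 1: the base points.} Let $N_i$ be as in Theorem \ref{KW}, and set
\[ F_i=\Gamma_i/N_i,\qquad A_i=N_i/[N_i,N_i],\qquad X_i=\widetilde M_i/N_i . \]
Section \ref{lengths} applies to the covering $\widetilde M_i/[N_i,N_i]\to X_i$,
whose deck group is $A_i$. The group $F_i$ acts on $X_i$ by isometries and on
$A_i$ by conjugation, and $|f\cdot a|_q=|a|_{f^{-1}q}$. Put $R=25C_0D$. We claim
that there are points $q_i\in X_i$ such that, writing $|a|=|a|_{q_i}$,
\begin{itemize}
\item[(a)] $|f\cdot a|\le C|a|$ for all $a\in A_i$ and all $f$ in
$S_i=\{f\in F_i : d(q_i,fq_i)<R\}$;
\item[(b)] the lengths of the indecomposable elements shorter than $\eps(n)$ lie
in at most $C$ intervals of the form $[r,2r]$.
\end{itemize}
Fix $p_i\in X_i$. By Lemma \ref{table} and the remarks after Theorem \ref{KW},
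the symmetric set $T_i=\{f : d(p_i,fp_i)<R+2\}$ has bounded cardinality. Apply
Lemma \ref{most} to $B_{R+3}(p_i)$ to obtain a set $U_i$. If $\eta$ is small
enough, then by volume comparison the points $q$ with $T_iq\subset U_i$ fill at
least half of $B_1(p_i)$. Each of them satisfies (a). By Lemmas \ref{scales} and
\ref{midpoint}, one of them also satisfies (b).

By Lemma \ref{table}, we may assume that $(F_i,S_i)=(F,S)$ is a fixed finitely
presented group with a fixed symmetric generating set.

\smallskip
{\em Step 2: orders of magnitude.} We may assume that the endpoints of the
intervals in (b), and their ratios, converge in $[0,\infty]$. Group together the
intervals whose ratios remain bounded. This gives constants $\Lambda\ge1$ and
$\tau>0$, and $m\ge0$ positive sequences $\rho_1,\ldots,\rho_m$ indexed by $i$,
with the following properties. Setting $\rho_{m+1}=\tau$, we have
$\rho_j/\rho_{j+1}\to0$ for $j\le m$, and every indecomposable element shorter
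than $\tau$ has its length in some $[\rho_j,\Lambda\rho_j]$ with $j\le m$.

Let $H_{i,0}=0$, and let $H_{i,j}$ be the subgroup of $A_i$ generated by the
elements of length at most $\Lambda\rho_j$. Then, for $0\le j\le m$,
\begin{equation}\label{gap}
|a|<\rho_{j+1}\quad\text{implies}\quad a\in H_{i,j}.
\end{equation}
By (a) and \eqref{gap}, each $H_{i,j}$ is an $F$-submodule when $i$ is large.

Fix $j$ with $1\le j\le m$, and a nonprincipal ultrafilter $\omega$. Let $L_j$
be the subgroup of the ultraproduct $\prod_\omega H_{i,j}/H_{i,j-1}$ represented
by sequences $(a_i)$ with $|a_i|=O(\rho_j)$. By (a), it is an $F$-module. No
element with length strictly between $\Lambda\rho_j$ and $\rho_{j+1}$ is
indecomposable. Decomposing repeatedly, we write any such sequence as a sum of
finitely many sequences with $|a_i|\le\Lambda\rho_j$. Elements of length at most
$\Lambda\rho_j$ represent only boundedly many classes modulo $H_{i,j-1}$, by
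volume comparison, since representatives of distinct classes give orbit points
at least $\rho_j$ apart by \eqref{gap}.

Choose finitely many sequences whose $i$th terms list these classes. They
generate $L_j$ as an abelian group, and their $i$th terms generate
$H_{i,j}/H_{i,j-1}$. Finitely many relations among them define the abelian group
$L_j$ and the action of $S$ on it. These relations hold among the $i$th terms
for $\omega$-almost every $i$. So, along a subsequence, every
$H_{i,j}/H_{i,j-1}$ is a quotient of the $F$-module $L_j$. We do this for each
$j$ in turn.

\smallskip
{\em Step 3: the top layer.} Let $N_i'\le N_i$ be the preimage of $H_{i,m}$. It
is normal in $\Gamma_i$. Let $x_i\in\widetilde M_i$ lie over $q_i$. Since $N_i$
is generated by elements moving $x_i$ by at most $6C_0D$, the group $N_i'$ is
normally generated by their commutators together with short lifts of the
generators of $H_{i,m}$. For large $i$, all of these move $x_i$ by less than
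$R$.

We may take $\tau\le\eps_0$. By \eqref{gap}, the elements of $\Gamma_i/N_i'$
that move the image of $x_i$ by less than $\tau/2$ have distinct images in $F$,
so there are at most $C_0$ of them. Lemma \ref{table} now presents
$\Gamma_i/N_i'$ by a table on a set of bounded size, and this set maps to $S$.
Along a subsequence, the homomorphism $\Gamma_i/N_i'\to F$ is therefore
independent of $i$. Its kernel $A_i/H_{i,m}$ is a fixed $F$-module $L_{m+1}$,
which is finitely generated as an abelian group because $N_i$ is finitely
generated.

\smallskip
{\em Step 4: the pair.} Put $L=L_1\oplus\cdots\oplus L_{m+1}$. We have shown
that $A_i$ has a filtration with $m+1$ factors, each a quotient of $L$. Hence
$A_i^{\otimes c}$ has a filtration with $(m+1)^c$ factors, each a quotient of
$L^{\otimes c}$. The commutator maps $A_i^{\otimes c}$ equivariantly onto the
$c$th lower central factor of $N_i$, and $N_i$ has step at most $n$. So there
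are $\Gamma_i$-invariant central series
\[ N_i=N_{i,0}\ge N_{i,1}\ge\cdots\ge N_{i,h}=1, \]
with $h$ independent of $i$, whose factors are quotients of
$L^*=\bigoplus_{c=1}^nL^{\otimes c}$. Let $I\subset\Z F$ be the annihilator of
$L^*$. The ring $\Z F/I$ embeds in $\operatorname{End}(L^*)$, so it is finitely
generated as an abelian group.

Each $\Gamma_i$ is generated by lifts of $S$ and $n$ elements of $N_i$. Thus
there are a free group $\Phi$ of finite rank and surjections
$\varphi_i:\Phi\to\Gamma_i$ that all induce the same map $\Phi\to F$. Define
\[ \Phi_l=\bigcap_i\varphi_i^{-1}(N_{i,l}),\qquad l=0,\ldots,h. \]
These are normal subgroups of $\Phi$, with $\Phi/\Phi_0=F$ and
$[\Phi_0,\Phi_l]\le\Phi_{l+1}$. The $F$-module $\Phi_l/\Phi_{l+1}$ embeds in
$\prod_iN_{i,l}/N_{i,l+1}$, so $I$ annihilates it.

Suppose that $\Phi/\Phi_l$ is finitely presented, as it is for $l=0$. Then
$\Phi_l$ is the normal closure of a finite set. So $\Phi_l/\Phi_{l+1}$ is
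finitely generated over $\Z F/I$, and hence over $\Z$. It follows that
$\Phi/\Phi_{l+1}$ is finitely presented. By induction,
$(G,E)=(\Phi/\Phi_h,\Phi_0/\Phi_h)$ is a nilpotent pair. Each $\varphi_i$
induces a surjection $G\to\Gamma_i$ with kernel in $E$, as required.
\end{proof}

\subsection{Positive and nonnegative Ricci curvature}

Call a class of groups {\em uniformly virtually nilpotent} if there is $C$ such
that each member has a subgroup of index at most $C$ and length at most $C$.

\begin{theorem}\label{positive}
Let $\calC$ be a class of groups.
\begin{enumerate}
\item The groups in $\calC$ are fundamental groups of closed manifolds of one
dimension with $\Ric>0$ if and only if they are finite and $\calC$ is uniformly
virtually nilpotent. A finite group of length at most $h$ occurs in dimension
$(7\cdot3^h-1)/2$.
\item The groups in $\calC$ are fundamental groups of closed manifolds of one
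dimension with $\Ric\ge0$ if and only if they are virtually abelian and $\calC$
is uniformly virtually nilpotent.
\end{enumerate}
\end{theorem}

\begin{proof}
The conditions are necessary by Theorem \ref{KW}, Myers' theorem and the
Cheeger--Gromoll theorem (\cite{cg}). For sufficiency it is enough to bound the
dimension, since we may then multiply by spheres.

Let $Y$ be a closed manifold of dimension $d\ge3$ with $\Ric>0$, and let
$\Gamma$ be a central extension of $\pi_1(Y)$ by $\Z/k$. Proposition
\ref{extension}, with the trivial lattice $\Z$, gives a principal circle bundle
$P\to Y'$ with $\pi_1(P)=\Gamma$. By Theorem \ref{drill} with $m=0$ and
$\kappa=0$, the manifold $Y'$ has a metric with $\Ric>0$. The Hopf action on
$S^3$ induces a free circle action on the lens space $S^3/\Z_k$, and an orbit
generates its fundamental group. Let $Y^*=P\times_{S^1}(S^3/\Z_k)$. Comparing
homotopy sequences shows that the inclusion of $P$ in $Y^*$ along an orbit
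induces an isomorphism of fundamental groups. Both the base and the fiber of
$Y^*\to Y'$ have $\Ric>0$, and the structure group acts by isometries. So a
connection metric with small enough fibers has $\Ric>0$ (\cite{nash}). The
dimension of $Y^*$ is $3d+1$. Starting from $S^3$ and repeating $h$ times, we
realize every finite group of length at most $h$ in the stated dimension.

Finite extensions are handled by induced actions, as in \cite{wilking}. Let
$\Gamma$ be finite. Passing to a normal core, we have a normal subgroup $N$ of
bounded length and bounded index $j$. It acts freely and isometrically on a
simply connected closed manifold $W$ of bounded dimension with $\Ric>0$. The
group $\Gamma$ acts isometrically on the space $W^j$ of $N$-equivariant maps
$\Gamma\to W$, and $N$ acts freely there. Embed $\Gamma/N$ in $SU(j+1)$. Then
$\Gamma$ acts freely and isometrically on $W^j\times SU(j+1)$, which proves the
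first part.

For the second part, let $\Gamma\in\calC$ have a normal subgroup $\Z^k$ of
finite index. Then $k$ is bounded, and the finite groups $\Gamma/\Z^k$ form a
uniformly virtually nilpotent class. By the first part, each acts freely and
isometrically on a simply connected closed manifold $W$ of bounded dimension
with $\Ric>0$. The group $\Gamma$ acts isometrically on $\R^k$, with $\Z^k$
acting as a lattice of translations. The manifold $(\R^k\times W)/\Gamma$ has
the required properties.
\end{proof}

\section{Examples}\label{examples}

\subsection{Unitriangular groups}

The finite Heisenberg groups behind the examples of \cite{bns} have analogs of
every step.

\begin{example}
Let $U_m(p)$ be the group of upper triangular $m\times m$ matrices over $\Z/p$
with ones on the diagonal. It has step $m-1$ and length at most $m(m-1)/2$. By
Theorem \ref{positive}, there is a single dimension in which $U_m(p)$ is the
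fundamental group of a closed manifold with $\Ric>0$ for every prime $p$. A
proper subgroup of $U_m(p)$ has index at least $p$. Thus, for each $s$, there is
a dimension in which no bound on the index guarantees a subgroup of step at most
$s$ in the fundamental group.
\end{example}

\subsection{When a family cannot be realized}

For a prime $p$ and a unit $v$ modulo $p$, let $\Gamma(p,v)=\Z/p\rtimes\Z$,
where the generator of $\Z$ acts as multiplication by $v$. All of these groups
satisfy the restrictions in Theorem 7 of \cite{kw}, with the same data.

\begin{example}
A family of groups $\Gamma(p,v)$ is realized in some $\calM(n,D)$ if and only if
there is one monic polynomial $\chi\in\Z[t]$, with constant term $\pm1$, such
that $\chi(v)\equiv0\pmod p$ for every member of the family.

Given $\chi$, let $E=\Z[t]/(\chi)$ and $G=E\rtimes\Z$, with the generator acting
as multiplication by $t$. Every member is a quotient of the pair $(G,E)$, so
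Theorem \ref{main} applies.

Conversely, by Theorem \ref{main} and multiplication of polynomials, we may
assume that all members are quotients of one pair $(G,E)$. Let $N$ be the image
of $E$ in $\Gamma(p,v)$. The quotient $F=\Gamma(p,v)/N=G/E$ is a fixed virtually
cyclic group. If $N$ does not contain $\Z/p$, then $F$ has an element of order
$p$. This happens for only finitely many $p$, and those members are covered by
the polynomials $t^{p-1}-1$. Otherwise $F$ is cyclic. If it has finite order
$k$, then $N=\Z/p\rtimes k\Z$ is nilpotent, so $v^k\equiv1$. If it is infinite,
then $N=\Z/p$ is a quotient of the $F$-module $E/[E,E]$. The two generators of
$F$ act on this finitely generated abelian group by automorphisms, so they
satisfy a common monic polynomial with constant term $\pm1$. That polynomial
vanishes at $v$ modulo $p$.

For instance, the groups $\Gamma(p,v)$ with $v^2\equiv v+1$ all occur in a
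single class $\calM(n,D)$. On the other hand, each $\calM(n,D)$ yields
$\Gamma(p,2)$ for only finitely many $p$, because $\chi(2)$ is odd, and hence
nonzero, for every polynomial $\chi$ as above.
\end{example}

\end{document}
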